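\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddc}{\mathrm{dd}^c}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remarq}{Remark}

\title{Calabi's uniqueness theorem for complete K\"ahler metrics with
nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a uniqueness theorem for K\"ahler metrics with prescribed Ricci form on
noncompact manifolds. If $\omega$ is a complete K\"ahler metric with nonnegative
Ricci curvature, $\omega+\ddc\phi$ is a K\"ahler metric with the same Ricci form
and $\phi$ has sublinear growth, then $\phi$ is constant. This growth rate is
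optimal, and the second metric need not be complete or comparable to the first.
We also give a one-sided statement, and one for subquadratic potentials on
Calabi--Yau manifolds with Euclidean volume growth.
\end{abstract}

\section{Introduction}

On a compact K\"ahler manifold, two cohomologous K\"ahler metrics with the same
Ricci form are equal; this is a theorem of Calabi \cite{Cal}. Since the work of
Tian and Yau \cite{TiYa}, many complete Ricci-flat K\"ahler metrics have been
constructed on noncompact manifolds, and one would like to know what remains of
this uniqueness. Some condition at infinity is needed, since $\C^n$ itself
carries complete Ricci-flat K\"ahler metrics that are not flat \cite{LeB}. So let
$\omega$ be a complete K\"ahler metric and $\omega_\phi=\omega+\ddc\phi$ be a
K\"ahler metric with the same Ricci form. Which growth condition on $\phi$ forces
$\omega_\phi=\omega$?

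For the linearized problem, the answer is the Liouville theorem of Cheng and Yau
\cite{ChYa}: if $\Ric\ge0$, a harmonic function with sublinear growth is
constant. The nonlinear problem is a complex Monge--Amp\`ere equation whose
ellipticity is not controlled. If the two metrics are uniformly equivalent, this
difficulty disappears and the case of a bounded $\phi$ follows from Moser's
theory in the form given by Saloff-Coste \cite{Sal}. Uniform equivalence is also
a hypothesis in the Liouville theorems of \cite{RiSc,Hei,LiLiZh}, and the
uniqueness theorem of Conlon and Hein \cite{CoHe} concerns asymptotically conical
metrics whose difference decays.

Much less is known when only the size of $\phi$ is given. On the flat $\C^n$,
Yu Wang \cite{Wan} proved uniqueness when $\phi=o(|z|^2)$. The closest result to
ours is due to Chiu and Sz\'ekelyhidi \cite{ChSz}. They proved uniqueness for
potentials with subquadratic growth when $\omega$ is Ricci-flat, is
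$\ddc$-exact and has Euclidean volume growth. Both proofs use the small
perturbation theorem of Savin \cite{Sav}, so they need regions where the rescaled
metric is almost Euclidean. The uniqueness of the bounded solutions of Tian and
Yau on manifolds with slow volume growth has also been studied by Yuanqi Wang.
A general complete Ricci-flat manifold may be collapsed at infinity and may have
unbounded curvature. To our knowledge, the question was open in this generality
even for bounded $\phi$.

We answer it under the sole hypothesis $\Ric\ge0$. If $r$ is the distance to a
point for the metric $\omega$, our main result (Theorem~\ref{th:main}) contains
the following statement.
\begin{quote}
\textbf{Theorem.} Let $(M,\omega)$ be a complete K\"ahler manifold with
nonnegative Ricci curvature and $\omega+\ddc\phi$ be a K\"ahler metric with the
same Ricci form as $\omega$. If $\phi=o(r)$, then $\phi$ is constant.
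\end{quote}

The Taub-NUT metric shows that two different metrics can occur when $\phi=O(r)$.
Theorem~\ref{th:main} is in fact a half-space type statement: for a potential
with subquadratic growth, a sublinear bound on one side is enough.

When $\omega$ is Ricci-flat with Euclidean volume growth, we can allow
$\phi=O(r^\beta)$ with $\beta<3/2$, and any $\beta<2$ if the tangent cone at
infinity is unique (Theorem~\ref{th:euclid}). No exactness is required. So this
applies, for instance, to the QALE metrics of Joyce \cite{Joy} on crepant
resolutions, which are not covered by \cite{ChSz}. We have not been able to remove
the hypothesis on the tangent cone for $3/2\le\beta<2$.

The aim of deducing nonlinear from linear uniqueness comes from Mazet's proof of the half-space theorem for entire
constant mean curvature $1/2$ graphs \cite{Maz}. He joins two solutions by a path
of solutions, whose velocity solves the linearized equation. This equation is not
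uniformly elliptic, but he compares it to an auxiliary complete metric with
controlled growth, and an energy argument in the spirit of Collin and Krust
\cite{CoKr} gives a linear uniqueness result. The nonlinear result follows by
integration along the path. Here we have no path of complete solutions at our
disposal; we use the segment from $\omega$ to $\omega_\phi$ and we introduce a
function $q\ge0$ that measures how far it is from being a path of solutions. The
linearized equations along the segment are compared to the fixed metric $\omega$.
The main point (Proposition~\ref{prop:defect}) is that two energy estimates, which
need only Lipschitz cut-off functions, show that $q$ is quadratically small. The
linear uniqueness can then be integrated over all scales, and this gives $q=0$
(Proposition~\ref{prop:uniq}). Two further ideas are borrowed: summing harmonic
replacements over dyadic scales is classical in elliptic regularity (see for
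example \cite{AvLi}), and measuring $\phi$ modulo pluriharmonic functions is as in
\cite{ChSz}.

Section~\ref{sec:def} fixes the notation and introduces the segment and its
defect. The integral estimates are proved in Section~\ref{sec:estim}. In
Section~\ref{sec:main}, the two theorems are deduced from
Proposition~\ref{prop:uniq}, whose proof occupies Section~\ref{sec:unik}.
Appendix~\ref{app:a} contains the linear estimate on manifolds with Euclidean
volume growth, and Appendix~\ref{app:b} the examples.

\section{K\"ahler potentials on manifolds with $\Ric\ge0$}
\label{sec:def}

\subsection{The ambient manifold}

Throughout, $(M,\omega)$ is a connected, complete, noncompact K\"ahler manifold of
complex dimension $n\ge2$ with $\Ric\ge0$. Distances, gradients and the Laplacian
$\Delta$ refer to $\omega$, and functions are integrated against $\omega^n$. We
set $\dd^c=\frac i2(\bar\partial-\partial)$, so $\ddc=i\partial\bar\partial$. We
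fix a point $o$, we denote by $r$ the distance to $o$, and we write
$$
B_R=\{r<R\},\qquad V(R)=\int_{B_R}\omega^n,\qquad
|f|_R=\frac1{V(R)}\int_{B_R}|f|.
$$
The constants $C$ never depend on the radii under consideration.

We use four classical facts (see \cite{ChYa,Li}). The first one is the volume
comparison
\begin{equation}\label{eq:doubling}
V(2R)\le4^nV(R).
\end{equation}
It gives $V(R)=O(R^{2n})$, and $|f|_\rho\le C|f|_R$ for $R/8\le\rho\le R$. We use
this last inequality without further mention, in particular to pass from dyadic
radii to arbitrary ones. The other facts are the mean value inequality, the
gradient estimate and the Harnack inequality:
\begin{align}
\sup_{B_{R/2}}f&\le C|f|_R
&&\text{if $f\ge0$ is subharmonic on $B_R$,}\label{eq:mean}\\
\sup_{B_{R/4}}|\nabla h|&\le CR^{-1}|h|_R
&&\text{if $h$ is harmonic on $B_R$,}\label{eq:grad}\\
\sup_{B_{R/2}}h&\le Ch(o)
&&\text{if $h\ge0$ is harmonic on $B_R$.}\label{eq:harnack}
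\end{align}
In particular, a harmonic function on $M$ which is bounded on one side is
constant.

\subsection{Uniqueness for the linearized equation}

We need the linear Liouville theorem in a quantitative form. If $P$ is a
finite-dimensional space of functions on $M$, we consider the seminorms
$$
E_R(f)=\min_{p\in P}|f-p|_R.
$$

\begin{defn}
Let $s>0$ and $P$ be a finite-dimensional space of pluriharmonic functions on $M$.
We say that $M$ has the property $\mathcal L(s,P)$ if there are $C$ and $R_0$ such
that
$$
E_\rho(h)\le C(\rho/R)^s|h|_R
$$
for all $R_0\le\rho\le R$ and all harmonic functions $h$ on $B_R$.
\end{defn}

By \eqref{eq:grad}, $M$ always has the property $\mathcal L(1,\R)$, where $\R$
stands for the constant functions.

\subsection{The segment between two metrics}

A \emph{potential} is a smooth real function $\phi$ on $M$ such that
$\omega_\phi=\omega+\ddc\phi$ is positive. It has \emph{subquadratic growth} if
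\begin{equation}\label{eq:growth}
|\phi|\le C(1+r)^\beta\quad\text{for some }0<\beta<2.
\end{equation}
To a potential we associate closed forms $T_j$ ($0\le j\le n-1$) and positive
functions $m_j$ ($0\le j\le n$) by
$$
T_j=\omega_\phi^j\wedge\omega^{n-1-j},\qquad
m_j\,\omega^n=\omega_\phi^j\wedge\omega^{n-j}.
$$
We have $m_0=1$ and
\begin{equation}\label{eq:step}
\ddc\phi\wedge T_j=(m_{j+1}-m_j)\,\omega^n.
\end{equation}

Let us assume now that $\phi$ solves the Monge--Amp\`ere equation
\begin{equation}\label{eq:ma}
(\omega+\ddc\phi)^n=\omega^n,
\end{equation}
that is $m_n=1$. With $\omega_t=\omega+t\,\ddc\phi$ and $c_j=\frac{n-1}2-j$, we
define
\begin{align*}
T&=\sum_{j=0}^{n-1}T_j=n\int_0^1\omega_t^{n-1}\,\dd t,\\
S&=\sum_{j=0}^{n-1}c_jT_j=\frac{n(n+1)}2\int_0^1(1-2t)\,\omega_t^{n-1}\,\dd t,\\
q&=\sum_{j=1}^{n-1}(m_j-1)=(n+1)\int_0^1\Big(\frac{\omega_t^n}{\omega^n}-1\Big)\dd t.
\end{align*}
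Only the sums are used in the proofs. The integrals show that $T$ and $S$ are the
mean and the first moment of the linearized operators along the segment, and that
$q$ is the defect of the segment. Summing \eqref{eq:step}, and using $m_0=m_n=1$
and $c_{j-1}-c_j=1$, we obtain
\begin{equation}\label{eq:TS}
\ddc\phi\wedge T=0,\qquad\ddc\phi\wedge S=q\,\omega^n.
\end{equation}

\section{Integral estimates}
\label{sec:estim}

\subsection{Pointwise computations}

If $U$ is a real $(n-1,n-1)$-form, we define a symmetric bilinear expression by
$\dd f\wedge\dd^cg\wedge U=\langle f,g\rangle_U\,\omega^n$. If $U$ is smooth and
closed, $\psi$ is smooth and $f$ is Lipschitz with compact support, Stokes' formula
gives
\begin{equation}\label{eq:stokes}
\int f\,\ddc\psi\wedge U=-\int\langle f,\psi\rangle_U.
\end{equation}

At a given point, we choose a coframe such that
$\omega=i\sum\theta_l\wedge\bar\theta_l$ and
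$\omega_\phi=i\sum\lambda_l\theta_l\wedge\bar\theta_l$, with $\lambda_l>0$. Then
$m_j$ is the mean of the products of $j$ numbers $\lambda_k$ with distinct indices.
Let $t_{j,l}$ be the same mean, restricted to the indices $k\ne l$. Writing
$\partial f=\sum f_l\theta_l$, we have $|\nabla f|^2=2\sum|f_l|^2$ and
\begin{equation}\label{eq:diag}
\langle f,g\rangle_{T_j}=\frac1n\sum_lt_{j,l}\re(f_l\bar g_l),\qquad
m_j=\frac1n\sum_lt_{j,l}.
\end{equation}
Hence
\begin{equation}\label{eq:upper}
0\le\langle f,f\rangle_{T_j}\le\tfrac12m_j|\nabla f|^2.
\end{equation}

If $\phi$ solves \eqref{eq:ma}, then $\prod\lambda_l=1$. The inequality of
arithmetic and geometric means gives $m_j\ge1$, and $m_1=1$ only where
$\omega_\phi=\omega$. So $q\ge0$, the function $q$ vanishes only where
$\omega_\phi=\omega$, and
\begin{equation}\label{eq:lap}
0\le\Delta\phi=2n(m_1-1)\le2nq.
\end{equation}
Summing \eqref{eq:upper}, we also get
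\begin{equation}\label{eq:upperT}
\langle f,f\rangle_T\le\tfrac12(n+q)|\nabla f|^2.
\end{equation}

The form $S$ vanishes where $q$ does. The next lemma makes this quantitative, with
no bound on the $\lambda_l$.

\begin{lem}\label{lem:point}
If $\phi$ solves \eqref{eq:ma}, there is $C=C(n)$ such that, for all $f$ and $g$,
$$
|\langle f,g\rangle_S|\le C\sqrt q\,|\nabla f|\,\langle g,g\rangle_T^{1/2}.
$$
\end{lem}

\begin{proof}
Let $\tau_l=\sum_jt_{j,l}$ and $\sigma_l=\sum_jc_jt_{j,l}$. By \eqref{eq:diag} and
the Cauchy--Schwarz inequality, it is enough to prove $\sigma_l^2\le Cq\tau_l$.

If $q\ge1$, we have $|\sigma_l|\le n\tau_l$ and $\tau_l\le n(n+q)\le n(n+1)q$,
which gives the inequality.

If $q\le1$, then $m_1\le2$, so $\lambda_k\le2n$ for all $k$. On $(0,2n]$ we have
$\lambda-1-\log\lambda\ge(\lambda-1)^2/(8n^2)$. Since $\sum\log\lambda_k=0$, we get
$$
\frac1{8n^2}\sum_k(\lambda_k-1)^2\le\sum_k(\lambda_k-1)=n(m_1-1)\le nq.
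$$
Each $t_{j,l}$ is a polynomial in the $\lambda_k$ with value $1$ at $(1,\dots,1)$,
so $|t_{j,l}-1|\le C\sqrt q$. As $\sum c_j=0$, this gives $|\sigma_l|\le C\sqrt q$.
We conclude since $\tau_l\ge t_{0,l}=1$.
\end{proof}

\subsection{A bound for the mixed volumes}

Our first estimate is a version of the Chern--Levine--Nirenberg inequalities
\cite{ChLeNi} in which the Hessian of the cut-off function does not appear. It does
not use the equation.

\begin{prop}\label{prop:mass}
Let $\phi$ be a potential and $L>0$ be such that $|\phi|\le L$ on $B_{2R}$. Then,
for $0\le j\le n$,
$$
\int_{B_R}m_j\le C(n)\Big(1+\frac L{R^2}\Big)^jV(2R).
$$
\end{prop}

\begin{proof}
Let $f=\phi+b$ with $b\in\R$, and let $\eta$ be Lipschitz with compact support. By
\eqref{eq:step} and \eqref{eq:stokes},
$$
\int\eta^2f\,(m_{j+1}-m_j)=-\int\eta^2\langle\phi,\phi\rangle_{T_j}
-2\int\eta f\langle\eta,\phi\rangle_{T_j}\le\int f^2\langle\eta,\eta\rangle_{T_j}.
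$$
So, by \eqref{eq:upper},
\begin{equation}\label{eq:cln}
\int\eta^2f\,(m_{j+1}-m_j)\le\frac12\int f^2|\nabla\eta|^2m_j.
\end{equation}
We take $b=2L$, so that $L\le f\le3L$ on $B_{2R}$. Let $R_j=(2-j/n)R$ and let
$0\le\eta\le1$ be equal to $1$ on $B_{R_{j+1}}$ and to $0$ outside $B_{R_j}$, with
$|\nabla\eta|\le n/R$. Then \eqref{eq:cln} gives
$$
\int_{B_{R_{j+1}}}m_{j+1}\le\Big(3+\frac{9n^2L}{2R^2}\Big)\int_{B_{R_j}}m_j.
$$
The result follows by induction from $m_0=1$.
\end{proof}

In particular, for a potential with subquadratic growth,
\begin{equation}\label{eq:start}
|m_j|_R=O(1)\quad\text{as }R\to\infty.
\end{equation}
If it solves \eqref{eq:ma}, we also have $|q|_R=O(1)$.

\subsection{A quadratic estimate for the defect}

The second estimate uses both identities in \eqref{eq:TS}.

\begin{prop}\label{prop:defect}
Let $\phi$ be a potential that solves \eqref{eq:ma} and $p$ be a pluriharmonic
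function. Then, for every $R>0$,
$$
\int_{B_R}q\le\frac{C(n)}{R^4}\int_{B_{2R}}(\phi-p)^2(1+q).
$$
\end{prop}

\begin{proof}
Let $\psi=\phi-p$, so $\ddc\psi=\ddc\phi$. Let $\eta$ and $\zeta$ be Lipschitz
functions with compact support. By \eqref{eq:TS}, \eqref{eq:stokes} and
Lemma~\ref{lem:point},
$$
\int\eta^2q=-2\int\eta\langle\eta,\psi\rangle_S\le
C\Big(\int\eta^2q\Big)^{1/2}\Big(\int|\nabla\eta|^2\langle\psi,\psi\rangle_T\Big)^{1/2}.
$$
Therefore
\begin{equation}\label{eq:second}
\int\eta^2q\le C\int|\nabla\eta|^2\langle\psi,\psi\rangle_T.
\end{equation}
Next we multiply $\ddc\psi\wedge T=0$ by $\zeta^2\psi$. This gives
$\int\zeta^2\langle\psi,\psi\rangle_T=-2\int\zeta\psi\langle\zeta,\psi\rangle_T$.
By the Cauchy--Schwarz inequality and \eqref{eq:upperT},
\begin{equation}\label{eq:first}
\int\zeta^2\langle\psi,\psi\rangle_T\le4\int\psi^2\langle\zeta,\zeta\rangle_T
\le2\int\psi^2|\nabla\zeta|^2(n+q).
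\end{equation}
We choose $\eta=1$ on $B_R$ and $\eta=0$ outside $B_{3R/2}$, then $\zeta=1$ on
$B_{3R/2}$ and $\zeta=0$ outside $B_{2R}$, both with gradient at most $2/R$. The
proposition follows from \eqref{eq:second} and \eqref{eq:first}.
\end{proof}

We will mostly use it in the following form.

\begin{lem}\label{lem:gain}
Let $\phi$ be a potential that solves \eqref{eq:ma}, and let $\beta<2$ and $a\ge0$.
Assume that $|q|_R=O(R^{-a})$ and that there are pluriharmonic functions $p_R$ with
$$
\sup_{B_{2R}}|\phi-p_R|=O(R^\beta),\qquad|\phi-p_R|_{2R}=O(R^{2-a}).
$$
Then $|q|_R=O(R^{-a-(2-\beta)})$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:defect} and \eqref{eq:doubling}, for large $R$,
$$
|q|_R\le CR^{\beta-4}|\phi-p_R|_{2R}+CR^{2\beta-4}|q|_{2R}
\le CR^{\beta-2-a}+CR^{2\beta-4-a},
$$
and $2\beta-4<\beta-2$.
\end{proof}

\section{The uniqueness theorems}
\label{sec:main}

We now state our two theorems. Their proofs rely on Proposition~\ref{prop:uniq},
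which is established in Section~\ref{sec:unik}.

\begin{thm}\label{th:main}
Let $(M,\omega)$ be a complete noncompact K\"ahler manifold with $\Ric\ge0$. Let
$\phi$ be a potential with subquadratic growth such that $\omega_\phi$ and $\omega$
have the same Ricci form. If one of the two functions $\max(\phi,0)$ and
$\max(-\phi,0)$ is $o(r)$ at infinity, then $\phi$ is constant.
\end{thm}

\begin{thm}\label{th:euclid}
Let $(M,\omega)$ be a complete Ricci-flat K\"ahler manifold with
$V(R)\ge cR^{2n}$ for some $c>0$. Let $\phi$ be a potential that satisfies
\eqref{eq:growth} and such that $\omega_\phi$ is Ricci-flat. Then
$\omega_\phi=\omega$ in each of the following cases:
\begin{itemize}
\item the tangent cone at infinity of $(M,\omega)$ is unique;
\item $\beta<3/2$.
\end{itemize}
\end{thm}

\subsection{Equality of the volume forms}

Both theorems reduce to statements about \eqref{eq:ma}.

\begin{lem}\label{lem:volume}
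Let $\phi$ be a potential with subquadratic growth. If $\omega_\phi$ and $\omega$
have the same Ricci form, then $\phi$ solves \eqref{eq:ma}.
\end{lem}

\begin{proof}
The hypothesis says that $\log m_n$ is pluriharmonic. So $m_n$ is subharmonic, and
it is bounded by \eqref{eq:start} and \eqref{eq:mean}. The harmonic function
$\log m_n$ is thus bounded from above, so it is constant. Let us write
$m_n=1+\kappa$ and assume $\kappa\ne0$.

Let $L=1+\sup_{B_{2R}}|\phi|$ and $f=\phi\pm2L$, where the sign is that of
$\kappa$. Let $\eta=1$ on $B_R$ and $\eta=0$ outside $B_{2R}$, with
$|\nabla\eta|\le1/R$. Summing \eqref{eq:cln} over $j$ and using \eqref{eq:start},
we get for large $R$
$$
|\kappa|\,L\,V(R)\le\kappa\int\eta^2f\le CL^2R^{-2}V(2R).
$$
Hence $|\kappa|\le CL/R^2$, which tends to $0$. This is a contradiction.
\end{proof}

\subsection{Construction of the harmonic replacements}

By \eqref{eq:lap}, $\phi$ is close to a harmonic function on every ball where $q$ is
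small in the mean.

\begin{lem}\label{lem:replace}
Let $\phi$ be a potential that solves \eqref{eq:ma}. There are harmonic functions
$h_j$ on $B_{2^j}$, $j\ge0$, such that
\begin{equation}\label{eq:between}
\inf_{B_{2^{j+1}}}\phi\le h_j\le\sup_{B_{2^{j+1}}}\phi
\end{equation}
and with the following properties. If $|q|_R=O(R^{-a})$ with $a\ge0$, then
\begin{equation}\label{eq:close}
|h_j-\phi|_{2^j}+|h_{j+1}-h_j|_{2^j}\le C2^{j(2-a)}.
\end{equation}
If moreover $a<2$, then
\begin{equation}\label{eq:centre}
|h_j(o)|\le C2^{j(2-a)}.
\end{equation}
\end{lem}

\begin{proof}
Let $R=2^j$ and $D$ be an open set with smooth boundary such that
$B_R\subset D$ and $\overline D\subset B_{2R}$. Let $h_j$ be the harmonic function
on $D$ which is equal to $\phi$ on $\partial D$. The maximum principle gives
\eqref{eq:between}, and also $h_j\ge\phi$ because $\Delta\phi\ge0$.

Let $e$ be the solution of $\Delta e=-1$ in $D$ with $e=0$ on $\partial D$. We claim
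that $e\le CR^2$. Let $\rho$ be the distance to a point of $\{r=3R\}$, so that
$R\le\rho\le5R$ on $D$. The Laplacian comparison $\Delta\rho\le(2n-1)/\rho$ gives
$$
\Delta\rho^{-2n}\ge4n\rho^{-2n-2}\ge(5R)^{-2n-2}
$$
on $D$, in the sense of distributions. So $e+(5R)^{2n+2}\rho^{-2n}$ is subharmonic
on $D$. It is at most $5^{2n+2}R^2$ on $\partial D$, which proves the claim.

Green's formula and \eqref{eq:lap} now yield
$$
\int_D(h_j-\phi)=\int_De\,\Delta\phi\le CR^2\int_{B_{2R}}q.
$$
This bounds the first term in \eqref{eq:close}, and the triangle inequality bounds
the second one. Finally, \eqref{eq:mean} and \eqref{eq:close} give
$|h_{j+1}(o)-h_j(o)|\le C2^{j(2-a)}$, and \eqref{eq:centre} follows by summation.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

By Lemma~\ref{lem:volume}, $\phi$ solves \eqref{eq:ma}. We may assume that
\eqref{eq:growth} holds with $1<\beta<2$. We first prove that
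\begin{equation}\label{eq:sublinear}
|\phi|_R=o(R).
\end{equation}

Suppose that $|q|_R=O(R^{-a})$ for some $a\in[0,2)$. By \eqref{eq:between}, there
are numbers $0\le\mu_j=o(2^j)$ such that one of the functions $\mu_j+h_j$ and
$\mu_j-h_j$ is nonnegative on $B_{2^j}$. The Harnack inequality and
\eqref{eq:centre} give
$$
\sup_{B_{2^{j-1}}}|h_j|\le C(|h_j(o)|+\mu_j)\le C2^{j(2-a)}+o(2^j).
$$
With \eqref{eq:close}, we obtain
$$
|\phi|_R\le CR^{2-a}+o(R).
$$
If $a>1$, this is \eqref{eq:sublinear}. If $a\le1$, then $|\phi|_R=O(R^{2-a})$, and
Lemma~\ref{lem:gain} with $p_R=0$ allows us to replace $a$ by $a+2-\beta$, which is
still less than $2$. By \eqref{eq:start}, we can start from $a=0$. After finitely
many steps we have $a>1$, so \eqref{eq:sublinear} is proved.

Since $M$ has the property $\mathcal L(1,\R)$, Proposition~\ref{prop:uniq} gives
$\ddc\phi=0$. So $\phi$ is harmonic, and it is constant by \eqref{eq:grad} and
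\eqref{eq:sublinear}. \qed

\subsection{Proof of Theorem~\ref{th:euclid}}

Again $\phi$ solves \eqref{eq:ma}. We use the following theorem of Chiu
\cite{Chi}: on a complete Ricci-flat K\"ahler manifold with Euclidean volume
growth, a harmonic function which is $O(r^s)$ for some $s<2$ is pluriharmonic.

If the tangent cone is unique, this theorem and Lemma~\ref{lem:cone} show that $M$
has the property $\mathcal L(s,P)$ for some $s\in(\beta,2)$ and some $P$. Since
$|\phi|_R=o(R^s)$, Proposition~\ref{prop:uniq} gives the result.

In the second case, we may assume $1<\beta<3/2$, so that $b=2\beta-2$ lies in
$(0,1)$. Proposition~\ref{prop:defect} with $p=0$ and \eqref{eq:start} give
$|q|_R=O(R^{b-2})$. Let $g_j=h_{j+1}-h_j$. By \eqref{eq:close} and \eqref{eq:grad},
we have $|\nabla g_j|\le C2^{j(b-1)}$ on $B_{2^{j-2}}$. This is summable, so
$h_j-h_j(o)$ converges locally uniformly to a harmonic function $h$ on $M$. On
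$B_{2^{i-2}}$ we have
$$
h-h_i=-h_i(o)+\sum_{j\ge i}\big(g_j-g_j(o)\big),
$$
so $|h-h_i|\le C2^{ib}$ there, by \eqref{eq:centre}. With \eqref{eq:close}, we
obtain $|\phi-h|_R=O(R^b)=o(R)$.

It follows that $|h|_R=O(R^\beta)$, so $h=O(r^\beta)$ by \eqref{eq:mean}. By Chiu's
theorem, $h$ is pluriharmonic. Thus $\phi-h$ is a potential with subquadratic growth
that defines the same metric as $\phi$. We apply Proposition~\ref{prop:uniq} to it,
with the property $\mathcal L(1,\R)$, and we get $\omega_\phi=\omega$. \qed

\section{From linear to nonlinear uniqueness}
\label{sec:unik}

It remains to prove the following statement.

\begin{prop}\label{prop:uniq}
Assume that $M$ has the property $\mathcal L(s,P)$ with $0<s<2$. Let $\phi$ be a
potential with subquadratic growth that solves \eqref{eq:ma}. If
$|\phi|_R=o(R^s)$, then $\ddc\phi=0$.
\end{prop}

The proof alternates between two implications. A small defect makes $\phi$ close to
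$P$, and if $\phi$ is close to $P$, the defect is smaller still. In this section
$\phi$ is as in the proposition and $\beta$ is given by \eqref{eq:growth}.

\subsection{Summation over the scales}

\begin{lem}\label{lem:sum}
If $|q|_R=O(R^{-a})$ for some $a\ge0$, then $E_R(\phi)=O(R^{2-a})$.
\end{lem}

\begin{proof}
If $2-a\ge s$, this follows from $E_R(\phi)\le|\phi|_R$. So we assume $2-a<s$. Let
$2^i\ge R_0$ and $J>i$. On $B_{2^i}$, we write
$$
\phi=(\phi-h_i)+\sum_{j=i}^{J-1}(h_j-h_{j+1})+h_J.
$$
The function $h_j-h_{j+1}$ is harmonic on $B_{2^j}$, and $h_J$ is harmonic on
$B_{2^J}$. So the property $\mathcal L(s,P)$ and \eqref{eq:close} give
$$
E_{2^i}(\phi)\le C2^{i(2-a)}+C\sum_{j=i}^{J-1}2^{(i-j)s}\,2^{j(2-a)}
+C2^{(i-J)s}|h_J|_{2^J}.
$$
Since $2-a<s$, the sum is at most $C2^{i(2-a)}$. Moreover
$$
|h_J|_{2^J}\le|\phi|_{2^J}+C2^{J(2-a)}=o(2^{Js}),
$$
so the last term tends to $0$ as $J\to\infty$. Hence
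$E_{2^i}(\phi)\le C2^{i(2-a)}$.
\end{proof}

\subsection{End of the proof}

Assume that $|q|_R=O(R^{-a})$ for some $a\ge0$. Let $p_R\in P$ be such that
$|\phi-p_R|_{4R}=E_{4R}(\phi)$. By Lemma~\ref{lem:sum},
$$
|\phi-p_R|_{2R}=O(R^{2-a}).
$$
Since $0\in P$, we have $|p_R|_{4R}\le2|\phi|_{4R}=O(R^\beta)$. As $p_R$ is
harmonic, \eqref{eq:mean} gives
$$
\sup_{B_{2R}}|\phi-p_R|=O(R^\beta).
$$
So Lemma~\ref{lem:gain} applies and $|q|_R=O(R^{-a-(2-\beta)})$.

By \eqref{eq:start}, the assumption holds for $a=0$. By induction, it holds for
every $a$. Taking $a>2n$, we find
$$
\int_{B_R}q=V(R)\,|q|_R=O(R^{2n-a})\longrightarrow0.
$$
Since $q\ge0$, it vanishes identically. Thus $\omega_\phi=\omega$, and
Proposition~\ref{prop:uniq} is proved. \qed

\appendix

\section{Harmonic functions and tangent cones}
\label{app:a}

In this appendix, $M$ has $\Ric\ge0$, Euclidean volume growth and a unique tangent
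cone at infinity. The arguments are of a well-known kind and follow Ding \cite{Din}
and Xu \cite{Xu}. We give them in order to obtain the precise estimate we need. We
write $\|f\|_R=|f^2|_R^{1/2}$, and we use the same notation for the balls of the
cone centered at its vertex.

By Cheeger and Colding \cite{ChCo}, the tangent cone is a metric cone $C(X)$. We use
the following two facts (see \cite{Din,Xu} and the references there).
\begin{itemize}
\item Let $R_i\to\infty$ and $f_i$ be harmonic on $B_{tR_i}$ with $\|f_i\|_{tR_i}$
bounded. After rescaling by $R_i^{-1}$, a subsequence converges locally uniformly to
a harmonic function $f$ on the ball of radius $t$ in $C(X)$. The $L^2$ inner
products over smaller balls converge, and $\|f\|_t\le\liminf\|f_i\|_{tR_i}$.
\item Such a function $f$ is a sum of homogeneous harmonic functions, whose degrees
belong to a closed discrete set $\mathcal D\subset[0,\infty)$ that depends only on
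$X$. The terms are orthogonal on each ball, so
$\|f\|_\rho^2=\sum_{\alpha\in\mathcal D}a_\alpha^2\rho^{2\alpha}$.
\end{itemize}

They imply a three circles property \cite{Xu}. If $\sigma\notin\mathcal D$, there is
$R_\sigma$ such that, for $R\ge R_\sigma$ and $f$ harmonic on $B_R$,
\begin{equation}\label{eq:three}
\|f\|_R\le2^\sigma\|f\|_{R/2}\quad\Longrightarrow\quad
\|f\|_{R/2}\le2^\sigma\|f\|_{R/4}.
\end{equation}
Indeed, a sequence of counterexamples gives a limit with $\|f\|_1\le2^\sigma$,
$\|f\|_{1/2}=1$ and $\|f\|_{1/4}\le2^{-\sigma}$. Then equality holds in the
Cauchy--Schwarz inequality $\|f\|_{1/2}^2\le\|f\|_1\|f\|_{1/4}$. This forces $f$ to
be homogeneous of degree $\sigma$, which is impossible.

\begin{lem}\label{lem:cone}
Let $0<\beta<2$. There is $s\in(\beta,2)$ with the following property. If $P$ is the
space of harmonic functions on $M$ that are $O(r^s)$, there are $C$ and $R_0$ such
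that $E_\rho(h)\le C(\rho/R)^s|h|_R$ for $R_0\le\rho\le R$ and $h$ harmonic on
$B_R$.
\end{lem}

\begin{proof}
We choose $\beta<s<\sigma<2$ such that $[s,\sigma]\cap\mathcal D=\emptyset$. The
space $P$ is finite-dimensional by \cite{CoMi}. It is enough to prove that, for all
large $R$ and all harmonic $f$ on $B_R$,
\begin{equation}\label{eq:onestep}
\min_{p\in P}\|f-p\|_{R/2}\le2^{-s}\|f\|_R.
\end{equation}
Indeed, \eqref{eq:onestep} can be iterated, and $\|h\|_{R/2}\le C|h|_R$ by
\eqref{eq:mean}.

First, every $p\in P$ satisfies $\|p\|_{2R}\le2^\sigma\|p\|_R$ for $R\ge R_\sigma$.
Otherwise, by \eqref{eq:three}, the opposite strict inequality would hold at all the
radii $2^jR$, and $p$ would not be $O(r^s)$.

Assume that \eqref{eq:onestep} fails for radii $R_i\to\infty$ and functions $f_i$
with $\|f_i\|_{R_i}=1$. For each $i$, we take a basis of $P$ which is orthonormal
for $\|\cdot\|_{R_i}$. Along a subsequence, these bases converge on the whole cone
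to an orthonormal basis of a space $P_\infty$. By the previous paragraph, the
elements of $P_\infty$ contain only degrees at most $\sigma$, hence less than $s$.
We may also assume that $f_i$ converges to a function $f$ on the unit ball.

For a harmonic function $g$ on this ball, we write $g=g'+g''$, where $g'$ contains
the degrees less than $s$ and $g''$ the degrees larger than $\sigma$. We have
$\|f''\|_{1/2}\le2^{-\sigma}<2^{-s}$. So $f'\notin P_\infty$, since otherwise
\eqref{eq:onestep} would hold for $f_i$ when $i$ is large.

Thus $g\mapsto g'$ is injective on $W=P_\infty\oplus\R f$, and
$\|g''\|_1\le C\|g'\|_1$ on $W$. Let $\alpha$ be the largest degree less than $s$.
For $g\in W$ and $0<t<1$, we have $\|g''\|_t\le Ct^{\sigma-\alpha}\|g'\|_t$ and
$\|g'\|_t\le2^\alpha\|g\|_{t/2}$. So we can fix $t$ such that
$\|g\|_t<2^s\|g\|_{t/2}$ for all nonzero $g\in W$.

This is a strict inequality between quadratic forms in finite dimension. Hence, for
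large $i$, the space $W_i=P+\R f_i$ has dimension $\dim P+1$, and its elements
satisfy $\|g\|_{tR_i}\le2^s\|g\|_{tR_i/2}$. Iterating \eqref{eq:three} with the
exponent $s$, we get
$$
\|g\|_\rho\le C\rho^s\|g\|_{R_s}\qquad\text{for }g\in W_i\text{ and }
R_s\le\rho\le tR_i.
$$
Let $g_i\in W_i$ be orthogonal to $P$ in $L^2(B_{R_s})$, with $\|g_i\|_{R_s}=1$. A
subsequence converges locally uniformly on $M$ to a harmonic function $g$ with
$\|g\|_\rho\le C\rho^s$ for $\rho\ge R_s$. By \eqref{eq:mean}, $g$ belongs to $P$.
But $g$ is orthogonal to $P$ and has norm $1$, which is a contradiction.
\end{proof}

\section{Some examples}
\label{app:b}

We check here that the growth rate in Theorem~\ref{th:main}, and the exponent $2$ in
Theorem~\ref{th:euclid}, cannot be improved.

Let $\omega$ be the Taub-NUT metric, seen as a complete Ricci-flat K\"ahler metric on
$\C^2$ as in \cite{LeB}. The action
$(z_1,z_2)\mapsto(e^{i\theta}z_1,e^{-i\theta}z_2)$ is isometric, and its Killing
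field has bounded length. So its moment map $\mu$ has bounded gradient. With a
suitable choice of sign, the flow of $\nabla\mu$ is
$F_t(z_1,z_2)=(e^tz_1,e^{-t}z_2)$. The Lie derivative of $\omega$ along $\nabla\mu$
is $2\,\ddc\mu$, so
$$
F_1^*\omega=\omega+\ddc\phi\qquad\text{with}\qquad
\phi=2\int_0^1\mu\circ F_t\,\dd t.
$$
Since $|\nabla\mu|$ is bounded, we have $|\mu|\le C(1+r)$ and
$|\mu\circ F_t-\mu|\le C$ for $0\le t\le1$. Hence $\phi=O(r)$. The metric
$F_1^*\omega$ is complete and Ricci-flat. It is different from $\omega$, because
$F_1$ fixes the origin and its differential there has the eigenvalue $e$. So $o(r)$
cannot be replaced by $O(r)$ in Theorem~\ref{th:main}, even if we only ask for
$\omega_\phi=\omega$. This also shows that the volume growth hypothesis is needed in
Theorem~\ref{th:euclid}.

Finally, on $\C^n$ with $\omega=\ddc|z|^2$, the potential
$\phi=|z_1|^2-\frac12|z_2|^2$ solves \eqref{eq:ma} and $\omega_\phi\ne\omega$. So
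$\beta=2$ is not allowed in Theorem~\ref{th:euclid}.

\end{document}
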